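\documentclass[centertags]{article}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Sol}{\mathcal{S}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\Ds}{\mathsf{D}}
\newcommand{\Bs}{\mathsf{B}}
\newcommand{\Ks}{\mathsf{K}}
\newcommand{\Ys}{\mathsf{Y}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\gen}[1]{\langle#1\rangle}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Gal}{Gal}
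\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\AH}{AH}

\title{$q$-Difference equations, tilting\\ and the lifting problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
  We give a necessary and sufficient condition, formulated entirely in
  characteristic $p$, for an action of an arbitrary finite group on $k[[z]]$
  to lift to characteristic zero. It rests on an explicit form of Riemann's
  existence theorem: after tilting, the $p$-group covers of the $p$-adic
  projective line are given by the solutions of Fuchsian $q$-difference
  equations with unipotent coefficients. We deduce a sharp bound for the radius
  on which such a cover splits, and an obstruction to lifting which involves
  the moduli of an action and not only its ramification.
\end{abstract}

\section{Introduction}

\subsection{Equations for covers of the $p$-adic line}

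Fix an algebraically closed field $k$ of characteristic $p>0$. A {\em local
$G$-action} is a faithful $k$-linear action $\phi$ of a finite group $G$ on
$k[[z]]$. It {\em lifts} if it is the reduction of an action on $R[[z]]$ for a
finite extension $R$ of $W(k)$, that is, of an action on the $p$-adic open
disk. The subject of this paper is the question
\begin{center}
  Which local actions lift?
\end{center}
By the local-global principle (\cite{Obus}, Theorem 3.1), an answer also
decides which curves with automorphisms come from characteristic zero.

All local actions lift if $G$ is cyclic, by Obus--Wewers \cite{OW} and Pop
\cite{Pop}. The same holds if $p$ is odd and $G$ is dihedral of order $2p^n$,
by Bouw--Wewers \cite{BoW} for $n=1$ and by Hayashi \cite{Hayashi} in general.
For arbitrary $G$, necessary conditions were found by Bertin \cite{Bertin},
by Chinburg--Guralnick--Harbater \cite{CGH}, and by Brewis--Wewers \cite{BW},
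who attach a Hurwitz tree to every action on the disk. These three conditions
depend only on the Artin character of $\phi$, and none of them is sufficient.

The constructions of lifts depend on Kummer theory, which writes down a cyclic
cover in terms of its branch points. For a nonabelian $p$-group, Riemann's
existence theorem describes the covers with given branch points, but provides no
equations from which to read off their reduction.

\vspace{1ex}
We supply such equations. Let $F$ be the completed algebraic closure of
$k((q-1))$, and let $U_d$ be the group of upper triangular unipotent
$d\times d$ matrices. Consider the equation
\begin{equation} \label{introeq}
   \Psi(qs)=\frac{1-g_1\xi_1s}{1-\xi_1s}\cdots\frac{1-g_r\xi_rs}{1-\xi_rs}\;\Psi(s),
   \qquad \xi_i\in F^\times,\quad g_i\in U_d(F).
\end{equation}
Its power series solution is given by a closed formula. The field $F$ is the
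tilt of an algebraically closed $p$-adic field $C$, so the $\xi_i$ determine
points of $\PP^1_C$. We prove (Theorem \ref{mainthm}) that
\begin{itemize}
\item for every choice of the $g_i$, the entries of $\Psi$ generate the tilt of
  a {\em finite} Galois cover of $\PP^1_C$, branched at these points and at
  $\infty$,
\item the ramification indices are the orders of $g_1,\ldots,g_r$ and of their
  product, and
\item every Galois cover with these branch points whose group is a $p$-group
  arises in this way.
\end{itemize}
For Fuchsian differential equations, finite monodromy is a delicate condition
on the residues. Here the $g_i$ are free parameters.

That local systems on a torus give rise to $q$-difference modules is familiar
from $(\varphi,\Gamma)$-modules and from the work of Scholze \cite{Schq} and
Morrow--Tsuji \cite{MT}. Frobenius structures on $q$-difference equations over
$p$-adic fields were studied by Andr\'e--Di Vizio \cite{AD}, Pulita
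\cite{Pulita} and Smirnov \cite{Smirnov}. The new point is that the modules
coming from branched $p$-group covers are given by the rational matrices in
\eqref{introeq}. Our main external tool is Scholze's primitive comparison
theorem \cite{SchH}.

\subsection{A criterion and a new obstruction for the local lifting problem}

The wild part of a local action is described by a unipotent matrix $\Phi$ of
algebraic power series over $k$. Theorem \ref{criterion} states that $\phi$
lifts {\em if and only if} there is an equation \eqref{introeq}, with the right
total ramification and symmetric under the tame quotient of $G$, such that
$\Psi\Phi^{-1}$ converges on the closed unit disk. This holds for every finite
group and every $p$, and the condition involves no object of characteristic
zero. It is an existence statement about the parameters $\xi_i,g_i$, and we
do not claim that it is easy to test in general.

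We give two concrete applications of the equations. Dwork and Robba \cite{DR}
bounded the radius on which an \'etale cover of a disk splits in terms of its
degree. For $p$-group covers of the line, Corollary \ref{radius} gives a sharp
bound in terms of the dimension of a faithful {\em modular} representation.

The second application is an obstruction of a new kind. Let $G$ be a $p$-group
with two generators and large centre, and let $y_i^p-y_i=f_i$, $i=1,2$, describe
the action of its Frattini quotient. If $\phi$ lifts, then $df_2/df_1$ is a
$p^h$-th power to high order, where $h$ depends on $G$ (Theorem
\ref{obstruction}). It follows that for every pair of conductors there are
actions of the Frattini quotient which extend to no liftable $G$-action,
whatever ramification is allowed in the kernel.

\section{$q$-Difference equations} \label{qdiff}

This section takes place in characteristic $p$. We define the equations, find
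their local normal forms, and construct a Frobenius structure in the simplest
case. Covers enter in Section \ref{covers}.

\subsection{} \label{setup}

Let $F$ be the completion of an algebraic closure of $k((q-1))$, with valuation
ring $\OO_F$ and maximal ideal $\m$. Let $\Gamma:=q^{\ZZ_p}$, a compact subgroup
of $F^\times$. For $j\geq1$ we have
\begin{equation} \label{smalldiv}
   \abs{q^j-1}=\abs{q-1}^{p^{v_p(j)}}\geq\abs{q-1}^j.
\end{equation}
We write $\gamma$ for the operator $f(s)\mapsto f(qs)$, and $F\gen{s}$ for the
ring of power series converging on $\abs{s}\leq1$. Note that
$(\gamma-1)^{p^N}=\gamma^{p^N}-1$.

Let $\Lambda$ be a finite-dimensional $F$-algebra and $J\subset\Lambda$ a
nilpotent ideal. For a commutative $F$-algebra $B$ put
\[
    \U(B):=1+J\otimes_FB.
\]
The main example is $\U=U_d$. In general, the {\em entries} of an element are
its coordinates in a basis of $\Lambda$. Every element of $\U(F)$ has $p$-power
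order. For $g\in\U(F)$ we put
\[
    S_g(s):=\frac{1-gs}{1-s}=1-(g-1)\frac{s}{1-s}.
\]

\begin{defn} \label{datum}
  A {\em Fuchsian datum} consists of elements $\xi_1,\ldots,\xi_r\in F^\times$,
  pairwise distinct modulo $\Gamma$, and elements $g_1,\ldots,g_r\in\U(F)$. Its
  {\em matrix} is
  \[
      A(s):=S_{g_1}(\xi_1s)\cdots S_{g_r}(\xi_rs).
  \]
  We put $g_0:=g_1\cdots g_r=A(\infty)$, and we let $e_i$ be the order of
  $g_i$, for $0\leq i\leq r$. The {\em solution} of the datum is the unique
  $\Psi\in\U(F[[s]])$ with $\gamma\Psi=A\Psi$ and $\Psi(0)=1$.
\end{defn}

If $A=1+\sum_{j\geq1}A_js^j$, then the coefficient of $s^j$ in $\Psi$ is
\begin{equation} \label{formula}
   \Psi_j=\sum_{0<j_1<\cdots<j_w=j}
     \frac{A_{j_w-j_{w-1}}\cdots A_{j_2-j_1}A_{j_1}}
          {(q^{j_1}-1)\cdots(q^{j_w}-1)}.
\end{equation}

\begin{lem} \label{convlem}
  Suppose that $J^{p^n+1}=0$ and that $\abs{\xi_i}\leq1$ for all $i$. Then
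  $\Psi$ converges for $\abs{s}<\abs{q-1}^{1+n(1-1/p)}$.
\end{lem}

\begin{proof}
The $A_j$ are bounded and lie in $J$, so only terms with $w\leq p^n$ occur in
\eqref{formula}. By \eqref{smalldiv} it suffices to show that
$\sum_ip^{v_p(j_i)}\leq j\,(1+n(1-1/p))$. Put $c_0=1$ and $c_a=p^a-p^{a-1}$ for
$a\geq1$, and let $p^b\leq j<p^{b+1}$. Then
\[
   \sum_ip^{v_p(j_i)}=\sum_{a=0}^b c_a\cdot\#\{i: p^a\mid j_i\}
      \leq\sum_{a=0}^bc_a\min(p^n,\,j/p^a).
\]
The terms with $a\leq\max(0,b-n)$ add up to at most $j$. There are at most $n$
other terms, and each is at most $(1-1/p)j$.
\end{proof}

\subsection{Normal forms}

Let $\OO_\Gamma$ be the ring of germs of rigid-analytic functions along
$\Gamma\subset\A^1_F$.

\begin{lem} \label{poincare}
  The operator $\gamma-1$ is surjective on $\OO_\Gamma$.
\end{lem}

\begin{proof}
Let $b$ be analytic on the closed disks of radius $\rho<1$ around the points of
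$\Gamma$. Choose $Q=q^{p^N}$ such that $\epsilon:=\abs{Q-1}$ satisfies
$\epsilon^{1-1/p}<\rho$. It suffices to solve $y(Qs)-y(s)=b(s)$ near each of the
finitely many cosets of $Q^{\ZZ_p}$ in $\Gamma$. After scaling $s$, we consider
$Q^{\ZZ_p}$ itself.

The polynomials $n_j:=\prod_{0\leq i<j}(s-Q^i)$ form an orthogonal basis for the
functions on $\abs{s-1}\leq\rho$. So $b/s=\sum_jb_jn_j$ with
$\abs{b_j}=O(\rho^{-j})$. Since
\[
    n_{j+1}(Qs)-n_{j+1}(s)=(Q^{j+1}-1)\,s\,n_j(s),
\]
a formal solution is $y=\sum_jb_jn_{j+1}/(Q^{j+1}-1)$. On the union of the disks
$\abs{s-Q^a}\leq\epsilon^p$, $0\leq a<p$, we have
$\abs{n_j}\leq\epsilon^{j+(p-1)\lfloor j/p\rfloor}$, while
$\abs{Q^j-1}\geq\epsilon^j$. Hence the $j$th term of $y$ is
$O((\epsilon^{1-1/p}/\rho)^j)$ on this neighbourhood of $Q^{\ZZ_p}$.
\end{proof}

We call $A$ and $A'$ {\em equivalent} near a $\gamma$-stable set if
$A'=\gamma(H)^{-1}AH$, where $H$ has values in $\U$ and is analytic near that
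set.

\begin{prop} \label{normalform}
  Let $A$ be the matrix of a Fuchsian datum.
  \begin{enumerate}
  \item[(i)] Near $0$ it is equivalent to $1$, and near $\infty$ to $g_0$.
  \item[(ii)] Near $\xi_i^{-1}\Gamma$ it is equivalent to $S_g(\xi_is)$, for
    some $g\in\U(F)$ of order $e_i$ with $g\equiv g_i \pmod{J^2}$.
  \end{enumerate}
\end{prop}

\begin{proof}
If $y$ has coefficients in $J^n$, then
\begin{equation} \label{gauge}
   \gamma(1+y)^{-1}A\,(1+y)\equiv A-(\gamma-1)y \pmod{J^{n+1}}.
\end{equation}
By \eqref{smalldiv}, $\gamma-1$ is bijective on the germs at $\infty$ which
vanish there. If $A\equiv g_0\pmod{J^n}$, we can therefore write
$A-g_0=(\gamma-1)y$ with $y(\infty)=0$, and \eqref{gauge} improves the
congruence. Induction on $n$ proves (i) at $\infty$. The argument at $0$ is the
same.

For (ii) we scale $s$ so that $\xi_i=1$. Then $A=H_1S_{g_i}H_2$ with
$H_1,H_2\in\U(\OO_\Gamma)$. In particular $(1-s)A$ is analytic near $\Gamma$,
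and this property is preserved by equivalence. Suppose that
$A\equiv S_g\pmod{J^n}$. By Lemma \ref{poincare},
\[
    A-S_g=c\,\frac{s}{1-s}+(\gamma-1)y,\qquad c\in J^n,\quad y\in J^n\otimes\OO_\Gamma.
\]
Replacing $g$ by $g-c$ and applying \eqref{gauge}, we get the congruence modulo
$J^{n+1}$. We start with $n=1$ and $g=g_i$. In this first step $c\in J^2$, so the
final $g$ is congruent to $g_i$ modulo $J^2$.

Finally, consider the cokernel of left multiplication by $(1-s)A$ on
$\Lambda\otimes F[[s-1]]$. Its isomorphism class as an $F[[s-1]]$-module is not
changed by invertible factors on either side. So it is $\Lambda$ with $s$ acting
as $g_i^{-1}$, and also $\Lambda$ with $s$ acting as $g^{-1}$. Hence $g$ and $g_i$
have the same order.
\end{proof}

\subsection{A Frobenius structure}

Let $e=p^n>1$, $\Lambda=F[T]/(T^e)$ and $J=(T)$. Put $S:=S_{1+T}$. Let $\Fr$ be
the operator which fixes $T$ and raises its coefficients to the $p$th power.
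The following proof adapts a device from the theory of
$(\varphi,\Gamma)$-modules, namely that $\gamma-1$ is invertible on the kernel of
$\psi$ (see \cite{Herr}).

\begin{lem} \label{frob}
  There is an element $M$ of $\U$, with entries in the perfection of the ring of
  analytic functions on $\A^1_F\setminus\Gamma$, such that
  $\gamma(M)\,S=\Fr(S)\,M$.
\end{lem}

\begin{proof}
The space $\A^1_F\setminus\Gamma$ is exhausted by the connected, $\gamma$-stable
affinoids
\[
   \{\,s:\ \abs{s}\leq\rho^{-1},\ \ \abs{s-c}\geq\rho\ \text{ for all }c\in\Gamma\,\},
   \qquad \rho<1.
\]
Let $B$ be the ring of one of them. We find $M'\in\U(B)$ with $M'(0)=1$ and
$\gamma(M')/M'=\Fr^{n+1}(S)/\Fr^n(S)$. Such an $M'$ is unique, because a
$\gamma$-invariant function has constant Taylor series at $0$. So these elements
glue, and we can take $M=\Fr^{-n}(M')$.

Let $\AH$ be the Artin--Hasse exponential. For $j$ prime to $p$, the map
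\[
    E_j:W_n(B)\to\U(B),\qquad (w_0,\ldots,w_{n-1})\mapsto\prod_i\AH(w_iT^{jp^i})
\]
is a homomorphism. With $\beta:=s/(1-s)$ we have
$S=1-T\beta=\prod_{p\nmid j}E_j([\beta]^j)^{-1/j}$. Moreover
$[\beta]^{p^n}=b^{p^n}$ in $W_n(B)$, where $b:=[s]/(1-[s])$. So it suffices to
write
\[
     h:=b^{jp^{n+1}}-b^{jp^n}
\]
as $(\gamma-1)y$, with $y\in W_n(B)$ vanishing at $s=0$.

The element $h$ is a rational function of $[s]$ with integer coefficients. Its
only pole is at $1$, and it vanishes at $0$ and $\infty$. For large $N$ its
denominator divides $1-[s]^{p^N}$ modulo $p^n$. Hence $h$ is a $\ZZ$-linear
combination of the elements $[s]^a/(1-[s]^{p^N})$ with $0<a<p^N$. For every
$N'\geq N$ it is therefore a combination of elements
\[
    [s]^a\,\Fr^{N'}\!\Big(\frac{1}{1-[s]}\Big),\qquad a>0,\quad p^N\nmid a.
\]
Put $c:=q^{a/p^{N'}}$. The map $w\mapsto[s]^a\Fr^{N'}(w)$ intertwines
$[c]\gamma-1$ with $\gamma-1$. It remains to see that $[c]\gamma-1$ is bijective
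on $W_n(B)$ when $N'$ is large.

On the $i$th graded piece of the Verschiebung filtration, it is the operator
$c^{p^i}\gamma-1$ on $B$. The spectral radius of $\gamma-1$ on $B$ is less than
$1$, because the norm of $\gamma^{p^l}-1$ tends to $0$ as $l\to\infty$. On the
other hand $\abs{c^{p^i}-1}\geq\abs{q-1}^{p^{N+n-N'}}$, which tends to $1$ as
$N'\to\infty$. Once this exceeds the spectral radius, $c^{p^i}\gamma-1$ is
invertible.
\end{proof}

\section{Covers of the projective line} \label{covers}

\subsection{} \label{tilting}

Let $C$ be the completed algebraic closure of $W(k)[1/p]$, and fix compatible
primitive roots of unity $\zeta_{p^n}$. We identify $F$ with the tilt of $C$, so
that $q=(1,\zeta_p,\zeta_{p^2},\ldots)$. The multiplicative map $F\to C$,
$\xi\mapsto\xi^\sharp$, is surjective, and its fibres in $F^\times$ are the cosets
of $\Gamma$. We normalize by $\abs{\xi}=\abs{\xi^\sharp}$, so that
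$\abs{q-1}=\abs{p}^{p/(p-1)}$.

Let $X=\PP^1_C$, with coordinates $s$ and $t=1/s$. Let $X_\infty\to X$ be the
perfectoid space obtained by adjoining all $s^{1/p^n}$. Its tilt is the
perfection of $\PP^1_F$, whose coordinate we also call $s$ (\cite{SchP}, \S8).
Away from $0$ and $\infty$, the map $X_\infty\to X$ is a pro-\'etale
$\ZZ_p$-torsor, and a generator acts on the tilt as $\gamma$.

Let $\Ds\subset X$ be the disk $\abs{s}\leq1$, and let $W\to\Ds$ be a connected
finite \'etale Galois cover. It stays connected after adjoining the $s^{1/p^n}$,
since $s$ has a simple zero on $W$. By the tilting equivalence (\cite{SchP},
\S7), its pullback to $X_\infty$ corresponds to a connected finite \'etale algebra
over $F\gen{s^{1/p^\infty}}$, and hence to one over $F\gen{s}$. A point of $W$
above $0$ embeds the latter into $F[[s]]$. We call the image
$W^\flat\subset F[[s]]$ the {\em tilt} of $W$. Since connectedness is preserved,
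$W^\flat$ determines $W$. If $W$ is the generic fibre of the unique formal lift of
an \'etale cover $\Spec B\to\Spec k[s]$, then
\begin{equation} \label{constanttilt}
     W^\flat=B\otimes_{k[s]}F\gen{s},
\end{equation}
because tilting is the identity modulo $p$.

Let $\OO^\flat$ denote the tilted completed structure sheaf on the pro-\'etale site
\cite{SchH}. We use three facts.
\begin{itemize}
\item[(F1)] If $V$ is a connected smooth rigid curve over $C$, then
  $\OO^\flat(V)=F$. Indeed, a section is a compatible system of $p$-power roots of
  an analytic function (\cite{SchS}, Proposition 3.23), and a function with such
  roots is constant on every disk.
\item[(F2)] If $V$ is a smooth proper curve over $C$, then
  $H^1(V,\FF_p)\otimes F\to H^1(V,\OO^\flat)$ is an isomorphism (\cite{SchH},
  Theorem 5.1 and its proof).
\item[(F3)] A finite \'etale rigid-analytic cover of an algebraic curve over $C$ is
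  algebraic (\cite{Lut}, Theorem 3.1).
\end{itemize}

\subsection{The sheaf of solutions}

Fix a Fuchsian datum and put $x_i:=\xi_i^\sharp$. Let $X^*$ be the complement in
$X$ of the points $s=0$, $s=\infty$ and $s=1/x_i$. For $V$ pro-\'etale over $X^*$
we set
\[
   \RR(V):=\OO^\flat(V\times_XX_\infty),\qquad
   \Sol(V):=\{\,\Theta\in\U(\RR(V)):\ \gamma\Theta=A\Theta\,\}.
\]
This makes sense because the preimage of $1/x_i$ in the tilt is
$\xi_i^{-1}\Gamma$.

If $V$ is affinoid perfectoid and splits the torsor $X_\infty$, then $\RR(V)$ is
the ring of continuous maps $\ZZ_p\to\OO^\flat(V)$. By Mahler expansion,
$\gamma-1$ is a surjective endomorphism of the sheaf $\RR$, with kernel
$\OO^\flat$. Solving the equation modulo successive powers of $J$, we see that
$\Sol$ is a torsor under $\U(\OO^\flat)$, acting on the right. By (F1), two
sections of $\Sol$ over a connected smooth curve differ by a constant in $\U(F)$.

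\begin{defn}
  Let $a\in X\setminus X^*$, and let $g\in\U(F)$ have order $e$. We say that
  $\Sol$ has {\em monodromy $g$ at $a$} if it has a section $\Theta$ over the
  Kummer cover of degree $e$ of a punctured disk around $a$, such that
  $\sigma\Theta=\Theta g$ for some generator $\sigma$ of the Galois group.
\end{defn}

\begin{prop} \label{localmon}
  The sheaf $\Sol$ has monodromy $1$ at $0$ and $g_0$ at $\infty$. At $1/x_i$ it has
  monodromy $g$, for some $g$ of order $e_i$ with $g\equiv g_i\pmod{J^2}$.
\end{prop}

\begin{proof}
By quasi-compactness, a neighbourhood of the fibre of $X_\infty$ over $a$ contains
the preimage of a disk around $a$. So we may replace $A$ by its normal form from
Proposition \ref{normalform}. At $0$ there is nothing left to prove.

At $\infty$ the normal form is $g_0$. Put $e=e_0$ and let $V$ be the Kummer cover
$v^e=s$. On $V\times_XX_\infty$ we have $s^{1/e}/v=\zeta_e^\kappa$, for a locally
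constant function $\kappa$ with values in $\ZZ/e$. Both $\gamma$ and the deck
transformation $v\mapsto\zeta_e^{-1}v$ increase $\kappa$ by $1$. So
$\Theta=g_0^\kappa$ is the required section.

At $1/x_i$ we may assume, after scaling, that $A=S_g$, where $g$ has order $e>1$.
By functoriality in $\Lambda$ we may also assume that $\Lambda=F[T]/(T^e)$ and
$g=1+T$. Now $X^*=X\setminus\{0,1,\infty\}$. With $M$ as in Lemma \ref{frob}, let
\[
     \Sol':=\{\,\Theta\in\Sol:\ \Fr(\Theta)=M\Theta\,\}.
\]
For any local section $\Theta$ of $\Sol$, the element $\Fr(\Theta)/(M\Theta)$ is
$\gamma$-invariant, so it lies in $\U(\OO^\flat)$. By Artin--Schreier theory, the
endomorphism $u\mapsto\Fr(u)/u$ of this sheaf is surjective, and its kernel is the
finite group $1+T\FF_p[T]/(T^e)$. Hence $\Sol'$ is a torsor under this finite
abelian group. By (F3) it is an algebraic cover of $X^*$.

A connected component $V$ of $\Sol'$ carries a tautological section $\Theta$ of
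$\Sol$, on which $\Gal(V/X^*)$ acts through a faithful character. Near $0$ and
$\infty$, this section differs by constants from the local sections found above.
So $V$ is unramified at $0$, and a generator of the inertia group at $\infty$ acts
on $\Theta$ by $g$. Thus $V$ is the cyclic cover of degree $e$ branched at $1$ and
$\infty$, and $\Theta$ shows that the monodromy at $1$ is $g$.
\end{proof}

\subsection{The correspondence}

Fix $\xi_1,\ldots,\xi_r\in\m\setminus\{0\}$, distinct modulo $\Gamma$. Let $\pi$ be
the pro-$p$ fundamental group of $X\setminus\{t=0,x_1,\ldots,x_r\}$, based at
$s=0$. It is free on generators $\tau_1,\ldots,\tau_r$ of inertia groups at the
$x_i$. A homomorphism $\rho$ from $\pi$ onto a finite group defines a connected
Galois cover $Z\to X$ with a point $z_0$ above $s=0$. The cover is \'etale over
$\Ds$. We write $Z_\Ds$ for the component of the preimage of $\Ds$ which contains
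$z_0$.

\begin{thm} \label{mainthm}
  To every tuple $(g_i)\in\U(F)^r$ there is attached a continuous homomorphism
  $\rho:\pi\to\U(F)$ with finite image, such that the following holds.
  \begin{enumerate}
  \item[(i)] The cover $Z$ has ramification index $e_i$ at $t=x_i$, and $e_0$ at
    $t=0$. Moreover $\rho(\tau_i)\equiv g_i^{c_i}\pmod{J^2}$, for integers $c_i$
    prime to $p$ which do not depend on the tuple.
  \item[(ii)] The entries of $\Psi$ generate $Z_\Ds^\flat$ as an
    $F\gen{s}$-algebra, and $\sigma\Psi=\Psi\rho(\sigma)$ for all
    $\sigma\in\Gal(Z_\Ds/\Ds)$.
  \item[(iii)] For $\U=U_d$, the map $(g_i)\mapsto\rho$ is a bijection onto the
    set of continuous homomorphisms $\pi\to U_d(F)$ with finite image.
  \end{enumerate}
\end{thm}

\begin{proof}
Let $e$ be the largest of the $e_i$, and let $Z_1\to X$ be obtained by adjoining
the $e$th roots of all $1-x_is$. By Proposition \ref{localmon}, each point of $Z_1$
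above $X\setminus X^*$ has a punctured neighbourhood over which $\Sol$ has a
section. We use these sections to glue the pullback of $\Sol$ to the trivial torsor
near each such point. The result is a $\U(\OO^\flat)$-torsor on the proper curve
$Z_1$.

If this torsor has a section modulo $J^n$, the obstruction to lifting it modulo
$J^{n+1}$ lies in $H^1(Z_1,\OO^\flat)\otimes J^n/J^{n+1}$. By (F2), it vanishes on
the maximal \'etale elementary abelian $p$-cover of $Z_1$. Repeating this argument
and passing to the Galois closure, we find a finite quotient of $\pi$, with cover
$Z_2\to X$, such that $\Sol$ has a section $\Theta$ over the preimage of $X^*$ in
$Z_2$.

Near the base point, $\Psi$ is also a section. We multiply $\Theta$ by a constant so
that the two agree there. By (F1) we have
\[
      \sigma\Theta=\Theta\,\rho(\sigma),\qquad\sigma\in\Gal(Z_2/X),
\]
for a homomorphism $\rho$ with values in $\U(F)$. As a homomorphism on $\pi$, it does
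not depend on $Z_2$, and it is functorial in $(\Lambda,J)$. The section $\Theta$
descends to $Z=Z_2/\ker\rho$.

Near a branch point, $\Theta$ differs by a constant from the local section of
Proposition \ref{localmon}. So $\rho$ maps a generator of the inertia group to a
conjugate of the local monodromy. This proves (i), except for the independence of
the $c_i$. That follows from functoriality, applied to the universal tuple
$g_i=1+N_i$ in
\[
     \Lambda_d:=F\gen{N_1,\ldots,N_r}/(N_1,\ldots,N_r)^d,
\]
where the $N_i$ are noncommuting variables.

Let $\rho_d$ belong to this universal tuple. The elements $\rho_d(\tau_i)-1$ are
congruent to $c_iN_i$ modulo $J^2$, so they are the images of the $N_i$ under an
automorphism of $\Lambda_d$. A tuple in $U_d(F)$ is the same as an algebra
homomorphism $\alpha$ from $\Lambda_d$ to the upper triangular matrices, and its
representation is $\alpha\circ\rho_d$. The values $\alpha(\rho_d(\tau_i))\in U_d(F)$
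can thus be prescribed arbitrarily, and they determine $\alpha$. This proves (iii).

For (ii), put $B:=Z_\Ds^\flat$ and $H:=\Gal(Z_\Ds/\Ds)$. Near each point above $s=0$,
the section $\Theta$ equals $\Psi$ times a constant. So it extends to all of
$Z_\Ds\times_XX_\infty$, and its entries lie in
$B\otimes_{F\gen{s}}F\gen{s^{1/p^\infty}}$. Let $\theta$ be an entry. Its coordinates
in a basis of $B$ over $F\gen{s}$ are traces
$\sum_{\sigma\in H}\sigma(\theta)\sigma(b)$, with $b$ in the dual basis. Each
$\sigma(\theta)$ is an $F$-linear combination of entries of $\Theta$, so its expansion
at $z_0$ has only integral exponents. Hence the coordinates lie in $F\gen{s}$, and
$\theta\in B$. Finally, $\rho$ is injective on $H$, so $\Theta$ separates the points of
every geometric fibre of $\Spec B\to\Spec F\gen{s}$. By Nakayama's lemma its entries
generate $B$.
\end{proof}

The proof of (ii) applies equally to every smaller closed disk around $s=0$.
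Therefore $Z$ splits over such a disk if and only if $\Psi$ converges on it.

\begin{cor} \label{radius}
  Let $Z\to\PP^1_C$ be a Galois cover whose group is a $p$-group with a faithful
  representation over $k$ of dimension at most $p^n+1$. If $Z$ is unramified over
  $\abs{s}<1$, then it splits over
  \[
        \abs{s}<\abs{p}^{\,n+1+1/(p-1)}.
  \]
  This radius is optimal.
\end{cor}

\begin{proof}
After scaling $s$ by constants of absolute value arbitrarily close to $1$, we may
assume that $Z$ is unramified over $\Ds$. The group embeds into $U_d(F)$ with
$d\leq p^n+1$, so $Z$ comes from a Fuchsian datum by Theorem \ref{mainthm} (iii). Now
apply Lemma \ref{convlem}. The bound is attained by $y^{p^{n+1}}=1+s$, whose group acts
faithfully by a Jordan block of size $p^n+1$.
\end{proof}

\section{Applications to the lifting problem}

\subsection{The criterion}

Let $\phi$ be a local $G$-action. Then $G=P\rtimes\ZZ/m$, where $P$ is a $p$-group and
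$p\nmid m$. Choose a parameter $t$ of $k[[z]]^P$ on which $G/P$ acts through $\mu_m$,
and let $\dd$ be the exponent of the different of $k[[z]]/k[[t]]$.

By \cite{Katz}, Theorem 1.4.1, the action extends to a connected smooth projective curve
$Y$ with $Y/P=\PP^1_k$. The cover $Y\to\PP^1_k$ is totally ramified at $t=0$, where it
induces $\phi$, and it is \'etale over $\Spec k[s]$, $s=1/t$. Let $B_\phi$ be the
coordinate ring of this \'etale cover, embedded into $k[[s]]$ by a point above $s=0$.

Fix an embedding $P\subset U_d(\FF_p)$. Since $U_d$-torsors on the affine line are
trivial, there is a matrix $\Phi\in U_d(B_\phi)$ with
\[
      \Phi(0)=1,\qquad \sigma\Phi=\Phi\,\sigma\quad\text{for }\sigma\in P.
\]
Its entries separate the points of each fibre, so they generate $B_\phi$ over $k[s]$.

\begin{thm} \label{criterion}
  The local action $\phi$ lifts to characteristic zero if and only if there is a
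  Fuchsian datum, with $\xi_i\in\m$ and $g_i\in U_d(F)$, such that
  \begin{enumerate}
  \item[(a)] $\sum_{i=0}^r(1-1/e_i)\leq\dd/\abs{P}$,
  \item[(b)] the set of pairs $(\xi_i,e_i)$, $i\geq1$, is stable under multiplication
    of the first entry by $\mu_m$, and
  \item[(c)] the entries of $\Psi\Phi^{-1}$ lie in $F\gen{s}$.
  \end{enumerate}
\end{thm}

Let $Y_\Ds\to\Ds$ be the generic fibre of the formal lift of $\Spec B_\phi$. We need the
following variant of the different criterion of Green and Matignon \cite{GM}.

\begin{lem} \label{genus}
  Let $Z\to X$ be a connected Galois cover, \'etale over $\Ds$, with
  $Z_\Ds\cong Y_\Ds$. Suppose that its ramification indices satisfy
  $\sum_x(1-1/e_x)\leq\dd/\abs{P}$. Then $Z$ has degree $\abs{P}$, and the normalization
  $\mathcal{Z}$ of $\PP^1_{\OO_C}$ in $Z$ is smooth, with special fibre $Y$.
\end{lem}

\begin{proof}
As $C$ is algebraically closed, $\mathcal{Z}$ is finite and finitely presented over
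$\PP^1_{\OO_C}$, with reduced special fibre. Let $N\abs{P}$ be the degree. The preimage of
$\Ds$ consists of $N$ copies of $Y_\Ds$, so the normalization of $\mathcal{Z}_k$ consists of
$N$ copies of $Y$. By flatness,
\[
      \chi(\OO_Z)=N\chi(\OO_Y)-\delta,
\]
where $\delta\geq0$ vanishes only if $\mathcal{Z}_k$ is smooth. The Riemann--Hurwitz
formula gives
\[
    \chi(\OO_Z)=N\abs{P}\Big(1-\frac12\sum_x\Big(1-\frac1{e_x}\Big)\Big)
       \geq N\Big(\abs{P}-\frac{\dd}{2}\Big)=N\chi(\OO_Y).
\]
Hence $\delta=0$. Since $\mathcal{Z}_k$ is connected, $N=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
Suppose that $\phi$ lifts. The other stabilizers on $Y$ are tame, so by the local-global
principle the $G$-curve $Y$ lifts over a subring of $\OO_C$. Let $Z$ be the generic fibre
over $C$. The quotient of the lift by $P$ is a projective line, and we lift $t$ to a
coordinate on which $G/P$ acts through $\mu_m$. Then $Z\to X$ is \'etale over $\Ds$, and
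$Z_\Ds=Y_\Ds$.

Let $x_1,\ldots,x_r$ be the nonzero branch points in the coordinate $t$. They are permuted
freely by $\mu_m$, so we can choose $\xi_i$ with $\xi_i^\sharp=x_i$ equivariantly. By
Theorem \ref{mainthm} (iii), the representation $\pi\to P\subset U_d(F)$ comes from a tuple
$(g_i)$. By part (i) of that theorem, (b) holds, and (a) holds with equality because $Y$ and
$Z$ have the same genus. By part (ii) and \eqref{constanttilt}, the entries of $\Psi$ lie in
$B_\phi\otimes F\gen{s}$, and $\sigma\Psi=\Psi\sigma$ for $\sigma\in P$. So $\Psi\Phi^{-1}$
is $P$-invariant, which is (c).

Conversely, let a datum with (a), (b), (c) be given, and let $Z$ be its cover. By (c), the
entries of $\Psi$ and of $\Phi$ generate the same $F\gen{s}$-algebra. So
$Z_\Ds^\flat=Y_\Ds^\flat$, and $Z_\Ds\cong Y_\Ds$.

Let $Z'$ be the compositum of the pointed covers $\zeta^*Z$, $\zeta\in\mu_m$. By (b) and
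Abhyankar's lemma, it has the same ramification indices as $Z$. Since $Y$ is Galois over
$\PP^1_k/\mu_m$, each $\zeta^*Y_\Ds$ is isomorphic to $Y_\Ds$, and so $Z'_\Ds\cong Y_\Ds$. By
(a) and Lemma \ref{genus}, $Z'$ has degree $\abs{P}$ and a smooth model $\mathcal{Z}'$ with
special fibre $Y$. By construction $Z'$ is Galois over $X/\mu_m$. Its Galois group has order
$\abs{G}$ and acts on $\mathcal{Z}'$. It acts faithfully on $Y$, because $Y\to\PP^1_k/\mu_m$ is
generically \'etale of degree $\abs{G}$. So it is $G$, and we have lifted the $G$-curve $Y$ to
$\OO_C$.

This lift is defined over a finitely generated $W(k)$-subalgebra of $\OO_C$, localized at the
point defining $Y$. That ring is flat over $W(k)$, so it has a local homomorphism to a finite
extension $R$ of $W(k)$. Completing the resulting $G$-curve over $R$ at the point above $t=0$,
we obtain a lift of $\phi$.
\end{proof}

\begin{rem}
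  The theorem puts no condition on the group generated by the $g_i$, or on the field
  containing their entries. That the cover has group $P$ is a consequence of (a) and (c). The
  proof also shows that the $\xi_i^\sharp$ are the branch points of a lift over $\OO_C$.
\end{rem}

\subsection{A new obstruction}

Let $G$ be a noncyclic $p$-group generated by two elements. Write $G'$ for its commutator
subgroup and $G^*$ for its Frattini subgroup. We assume that, for an integer $h\geq1$,
\begin{equation} \label{large}
    [N_G(\gen{\sigma}):\gen{\sigma}]\ \geq\ p^h\cdot[G:\gen{\sigma}G']
    \qquad\text{for all }\sigma\in G\setminus G^*.
\end{equation}

\begin{exa}
  Condition \eqref{large} holds if the centre has rank $c$ with $p^c\geq p^h\abs{G/G'}$. For
  $p\geq5$, the free two-generator group of exponent $p$ and class $3$, which has order $p^5$,
  satisfies it with $h=1$. In the $n$th quotient of the free group of rank $2$ by its lower
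  $p$-central series, $\abs{G/G'}=p^{2n}$ while $c$ grows exponentially with $n$. So for every $h$,
  every $p$-group with two generators is a quotient of one satisfying \eqref{large}.
\end{exa}

Let $\phi$ be a local $G$-action. A nonzero homomorphism $\chi:G\to\FF_p$ corresponds to an
equation $y^p-y=f_\chi$ with $\sigma y=y+\chi(\sigma)$, for a unique $f_\chi\in k[s]$ with all
exponents prime to $p$. Its {\em conductor} is $n_\chi:=\deg f_\chi+1$. Choose a basis
$\chi_1,\chi_2$ such that $\chi_1$ has minimal conductor, and write $f_i,n_i$ for
$f_{\chi_i},n_{\chi_i}$. Then $\chi_2-a\chi_1$ has conductor $n_2$ for all $a\in\FF_p$.

\begin{thm} \label{obstruction}
  If $\phi$ lifts, then $p^{h+1}\mid n_1$, $p^h\mid n_2$, and
  \[
      \frac{df_2}{df_1}\ \in\ \big(k((t))^\times\big)^{p^h}\cdot
           \big(1+t^{\,n_1-n_1/p}\,k[[t]]\big).
  \]
\end{thm}

We fix a lift and use the notation of the proof of Theorem \ref{criterion}. After a small
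translation of $t$, the point $t=0$ is not a branch point. Let $\Ys$ be the open disk on which
$G$ acts, lying above $\abs{t}<1$.

A branch point has {\em type} $a\in\FF_p$ if its inertia group has image $\ker(\chi_2-a\chi_1)$ in
$G/G^*$. It has {\em type} $\infty$ if the image is $\ker\chi_1$. Let $\Sigma_a$ be the set of
points of type $a$, and let $\Sigma$ be the union of the $\Sigma_a$. The character $\chi$
corresponding to $a$ is ramified exactly at $\Sigma\setminus\Sigma_a$. Its cover has good
reduction, so this set has $n_\chi\geq2$ elements. Hence all $\Sigma_a$ with $a\in\FF_p$ have the
same cardinality $\lambda$, and
\begin{equation} \label{counts}
     n_1=p\lambda,\qquad n_2=(p-1)\lambda+\abs{\Sigma_\infty}.
\end{equation}
Put $D_a:=\prod_{x_i\in\Sigma_a}(t-\xi_i)\in\OO_F[t]$. The next lemma shows that these polynomials
form a pencil, up to units. Similar pencils occur in Pagot's work \cite{Pagot} on logarithmic
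differential forms.

\begin{lem} \label{pencil}
  \begin{enumerate}
  \item[(i)] There is a rational function $\theta\in F(t)$ with reduction $df_2/df_1$ such that,
    for all $a\in\FF_p$,
    \[
         \theta-a=u_aD_a/D_\infty,\qquad u_a\in\OO_F[[t]]^\times.
    \]
  \item[(ii)] For $x_i,x_j\in\Sigma$ we have $\abs{x_i-x_j}=\abs{\xi_i-\xi_j}$.
  \end{enumerate}
\end{lem}

\begin{proof}
Apply Theorem \ref{mainthm} to $\chi\neq0$, viewed as a representation in $U_2$. The upper right
entry of $g_i$ is $a_i=c_i^{-1}\chi(\tau_i)\in\FF_p$, and $\sum_ia_i=0$ because $e_0=1$. Put
$p_j:=\sum_ia_i\xi_i^j$ and write $f_\chi=\sum_jb_js^j$. The upper right entry of $\Psi$ is
$-\sum_jp_js^j/(q^j-1)$. By Theorem \ref{mainthm} (ii), it differs from
$y=-\sum_{n\geq0}f_\chi^{p^n}$ by an element of $F\gen{s}$.

For $p\nmid j$, the coefficient of $s^{jp^n}$ in this difference is $(b_j-p_j/(q^j-1))^{p^n}$. It
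tends to $0$ as $n\to\infty$, so $p_j/(q-1)\equiv jb_j\pmod{\m}$. Since $p_{pj}=p_j^p$, this
congruence holds for all $j\geq1$. Therefore
\[
     w_\chi:=\frac{1}{q-1}\sum_i\frac{a_i}{t-\xi_i}=\sum_{j\geq1}\frac{p_j}{q-1}\,t^{-j-1}
\]
has reduction $-df_\chi/dt$. This reduction has a pole of order $n_\chi$ at $0$, and $w_\chi$ has
exactly $n_\chi$ poles. So if $\chi$ corresponds to the type $a$, then
\[
     w_\chi=u_\chi\Big/\prod_{b\neq a}D_b,\qquad u_\chi\in\OO_F[t]\cap\OO_F[[t]]^\times.
\]
As $w_\chi$ is linear in $\chi$, the function $\theta:=w_{\chi_2}/w_{\chi_1}$ satisfies (i).

For (ii), let $i\neq j$ and choose $\chi$ ramified at both points. The residue of $w_\chi$ at
$\xi_i$ has absolute value $\abs{q-1}^{-1}$, and it follows that
$\abs{\xi_i-\xi_j}\geq\abs{q-1}$. We may assume $\abs{\xi_i}=\abs{\xi_j}$. Then $u:=\xi_i/\xi_j$
satisfies $\abs{u-1}>\abs{q-1}$. Put $v_n:=(u^{1/p^n})^\sharp$. For large $n$ we have
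$\abs{v_n-1}=\abs{u-1}^{1/p^n}$. For $n\geq1$ the right hand side exceeds $\abs{\zeta_p-1}$, so this
equality implies $\abs{v_n^p-1}=\abs{v_n-1}^p$. Descending induction gives
$\abs{v_0-1}=\abs{u-1}$.
\end{proof}

For a closed disk $\Bs$ inside $\abs{t}<1$, with Gauss norm $\abs{\cdot}_\Bs$, we put
\[
      \Pi_a(\Bs):=\prod_{x\in\Sigma\setminus\Sigma_a}\abs{t-x}_\Bs.
\]
The next lemma applies Bertin's count of fixed points \cite{Bertin} at an inner edge of the
Hurwitz tree of \cite{BW}.

\begin{lem} \label{divisible}
  Suppose that the radius of $\Bs$ exceeds $\Pi_a(\Bs)$ for all $a\in\PP^1(\FF_p)$. Then
  $\abs{\Sigma_b\cap\Bs}$ is divisible by $p^h$, for all $b$.
\end{lem}

\begin{proof}
Fix $a$, and consider the corresponding degree $p$ cover of $\abs{t}<1$. It is a disk, with
coordinate $z$ and with an automorphism $\tau$ of order $p$. Let $y$ be a point above $\Bs$, and put
$r_0:=\abs{\tau y-y}$. For $r\geq r_0$, $r>0$, the disk $\abs{z-y}\leq r$ is stable under $\tau$, and
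its image $\Bs_r$ has radius $r^p$. The zeros of $\tau z-z$ are simple and are the ramification points.
So the norm of $\tau z-z$ on this disk is $\Pi_a(\Bs_r)^{1/p}$. If $r_0>0$, this norm is at least $r_0$
for $r=r_0$, whence $\Pi_a(\Bs_{r_0})\geq r_0^p$.

On the disks containing $\Bs$, the function $\log(\text{radius}/\Pi_a)$ is concave in the logarithm of
the radius. It is positive at $\Bs$ and tends to $0$ as the radius tends to $1$. So it is positive
throughout. It follows that $\Bs=\Bs_r$ for some $r>r_0$, and that $\tau$ acts trivially on the reduction
of the preimage of $\Bs$.

Let $\tilde\Bs\subset\Ys$ be a closed disk above $\Bs$, with coordinate $w$. Its inertia group surjects
onto the inertia group in every quotient, so by the above it lies in no maximal subgroup. Hence it is $G$.
Thus each $\sigma\in G$ acts on $C\gen{w}$, with operator norm $\|\sigma-1\|=\abs{\sigma w-w}<1$.

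Let $\sigma\notin G^*$, and write $G=\gen{\sigma,\sigma'}$. Then $G'$ is the normal closure of
$[\sigma,\sigma']$, so for $c\in G'$ we have
\[
      \|c-1\|\leq\|\sigma-1\|\cdot\|\sigma'-1\|<\|\sigma-1\|.
\]
Therefore all elements of the coset $\sigma G'$ have the same number $i(\sigma)$ of fixed points in
$\tilde\Bs$.

Let $\bar\sigma$ be the image of $\sigma$ in $G/G'$, and let $\nu$ be the number of branch points in $\Bs$
whose inertia groups have image $\gen{\bar\sigma}$. Stabilizers are cyclic, and no element of $\sigma G'$ is
a $p$th power. So a fixed point of such an element has the group generated by that element as its
stabilizer. Conversely, if the stabilizer $G_y$ of a point has image $\gen{\bar\sigma}$, then it contains
$\abs{G_y}/\abs{\gen{\bar\sigma}}$ elements of $\sigma G'$. Counting pairs, we get
$\abs{G'}\,i(\sigma)=\nu\,\abs{G}/\abs{\gen{\bar\sigma}}$, that is,
\[
      \nu=i(\sigma)\big/[G:\gen{\sigma}G'].
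\]
The group $N_G(\gen{\sigma})/\gen{\sigma}$ acts freely on the fixed points of $\sigma$. So \eqref{large}
shows that $p^h\mid\nu$. Each $\abs{\Sigma_b\cap\Bs}$ is a sum of such numbers $\nu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{obstruction}]
For $x\in\Sigma_a$, let $\Ks$ be the closed disk around $x$ of radius
\[
     \epsilon_\Ks:=\prod_{x'\in\Sigma\setminus\Sigma_a}\abs{x-x'}.
\]
We call $\Ks$ a {\em cluster} of type $a$. The product has at least two factors, all less than $1$, so $\Ks$
contains no point of another type. It follows that two clusters are equal or disjoint. A disk $\Bs$ slightly
larger than $\Ks$ satisfies the hypothesis of Lemma \ref{divisible}. Indeed, $\Pi_a(\Bs)=\epsilon_\Ks$, and
for $b\neq a$ the product $\Pi_b(\Bs)$ has the radius of $\Bs$ as one of at least two factors. So the number
of points of $\Sigma$ in each cluster is divisible by $p^h$. With \eqref{counts}, this proves the two
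divisibilities.

By Lemma \ref{pencil} (ii) we may regard the clusters as disks over $F$. Choose one of the $\xi_i$ in each
cluster $\Ks$, and call it $c_\Ks$. Put
\[
      L:=D_\infty\Big/\prod_{a\in\FF_p}D_a,
\]
and let $L'$ be obtained from $L$ by moving every zero and pole to the chosen point of its cluster. Then $L'$
is a $p^h$-th power in $F(t)$.

Put $\alpha_\Ks:=a$ if $\Ks$ has type $a\in\FF_p$, and $\alpha_\Ks:=0$ if it has type $\infty$. By Lemma
\ref{pencil} (i),
\[
     (\theta-a)L=u_a\Big/\prod_{b\in\FF_p,\ b\neq a}D_b\qquad(a\in\FF_p).
\]
So $(\theta-\alpha_\Ks)L$ has no pole in $\Ks$. Its absolute value on $\Ks$ is
$\abs{D_\infty}_\Ks/\epsilon_\Ks$ if the type is finite, and $\abs{D_0}_\Ks/\epsilon_\Ks$ if it is $\infty$. In
both cases
\begin{equation} \label{keybound}
      \epsilon_\Ks\cdot\abs{(\theta-\alpha_\Ks)L}_\Ks<1.
\end{equation}

Write $\Res_\Ks$ for the sum of the residues at the points of $\Ks$. For $j\geq0$ define
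\[
   \mu_j:=\sum_\Ks\Res_\Ks(t^j\theta L\,dt)=\sum_\Ks\alpha_\Ks\Res_\Ks(t^jL\,dt),\qquad
   \mu_j':=\sum_\Ks\alpha_\Ks\Res_\Ks(t^jL'\,dt).
\]
We claim that $\mu_j\equiv\mu_j'\pmod\m$.

The function $L'/L-1$ vanishes at $\infty$ and has poles only in the clusters. So it is the sum of its polar
parts $E_\Ks$ in the clusters. On a disk slightly larger than $\Ks$, the function $L'/L$ has Gauss norm $1$.
Hence the coefficient of $(t-c_\Ks)^{-l}$ in $E_\Ks$ has absolute value at most $\epsilon_\Ks^l$. In particular
$E_\Ks$ has Gauss norm at most $1$ on $\Ks$, and at most $\epsilon_\Ks$ on the unit disk. The contribution of
$E_\Ks$ to $\mu_j'-\mu_j$ is
\[
   \sum_{\Ks'}\alpha_{\Ks'}\Res_{\Ks'}(t^jLE_\Ks\,dt)
    =\sum_{\Ks'}\Res_{\Ks'}(t^j\theta LE_\Ks\,dt)-\Res_\Ks\big(t^j(\theta-\alpha_\Ks)LE_\Ks\,dt\big).
\]
The first term on the right is the sum of all residues in $\abs{t}<1$. As $\theta L$ has Gauss norm $1$ on the
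unit disk, it has absolute value at most $\epsilon_\Ks<1$. The second term lies in $\m$ by \eqref{keybound}. This
proves the claim.

The series $\sum_j\mu'_jt^{-j-1}$ is an $\FF_p$-linear combination of polar parts of $L'$, so it is a $p^h$-th
power. Thus $\mu_j\in\m$ unless $p^h\mid j+1$. On the other hand, $\theta L=u_0/\prod_{a\in\FF_p^\times}D_a$, so the
reduction of $\sum_j\mu_jt^{-j-1}$ is the polar part of $\bar u_0/t^{(p-1)\lambda}$. Since $p^h\mid\lambda$, the unit
$\bar u_0$ is a $p^h$-th power modulo $t^{(p-1)\lambda}$. Finally,
$df_2/df_1=\bar u_0\,t^{\lambda-\abs{\Sigma_\infty}}$, where the exponent is divisible by $p^h$, and
$(p-1)\lambda=n_1-n_1/p$.
\end{proof}

\begin{cor} \label{noextension}
  Suppose that $G$ satisfies \eqref{large} with $p^h\geq3$. For all $n_2\geq n_1\geq2$ with
  $n_1,n_2\not\equiv1\pmod p$, there is a local action of $G/G^*$ with conductors $n_1,n_2$ which is not the quotient
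  of any liftable local $G$-action.
\end{cor}

\begin{proof}
If the divisibilities of Theorem \ref{obstruction} fail, any action with these conductors will do. Otherwise put
$\kappa=1$ for $p$ odd and $\kappa=2$ for $p=2$. Take $c\in k\setminus\FF_p$ and
\[
      f_1=s^{n_1-1},\qquad f_2=c\,s^{n_2-1}+s^{n_2-1-\kappa}.
\]
Then $df_2/df_1=t^{n_1-n_2}(c+c't^\kappa)$ with $c'\neq0$, and $0<\kappa<p^h\leq n_1-n_1/p$. So the conclusion of
Theorem \ref{obstruction} does not hold.
\end{proof}

\begin{rem}
  The maximal pro-$p$ quotient of the absolute Galois group of $k((t))$ is free. So the actions in Corollary
  \ref{noextension} do extend to local $G$-actions, with arbitrarily large ramification in $G^*$. For $p=2$, every
  local action of $G/G^*\cong(\ZZ/2)^2$ lifts, by Pagot \cite{PagotThesis}. In that case the obstruction is therefore
  not inherited from the quotient, although it is expressed in terms of the quotient alone.
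\end{rem}

\end{document}
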